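# Stable motions of high energy particles without non-degeneracy conditions on the interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** A gas of $N$ particles, held in a smooth bounded container by a wall potential, is shown to have a positive measure set of quasi-periodic motions on every sufficiently high energy level, with no non-degeneracy condition on the interaction. In dimension $d\ge 3$ this holds for a generic container with a KAM-nondegenerate elliptic billiard orbit, simultaneously for all $N$ and for all pair potentials that are smooth away from the origin. In the plane it holds for every container with positively curved boundary, for all $N$, and for a class of potentials that includes the Coulomb, Newton, Yukawa and Lennard-Jones ones. In particular, these systems are non-ergodic at all large energies.

## 1 Introduction

Does the failure of ergodicity in a hot gas depend on the law by which its particles interact? We show that, for large classes of containers, it does not. We construct stable motions in which all particles are fast but their energies have very different orders of magnitude. Each particle then feels the faster ones only through a static averaged field, and it hardly feels the slower ones. All the twist required by KAM theory comes from the walls.

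**Hard spheres and their smoothing.** The ergodic theory of hard spheres rests on the instability of collisions [13, 14]. Smoothing the potential can destroy this instability and create islands, as shown by Turaev and Rom-Kedar for one particle [16] and by Donnay for two [6]. Transversal reflections behave better: near them the smooth flow converges to the billiard flow with all derivatives [11, 16].

**Choreographies.** For arbitrary $N$, the strongest result known to us is due to Rom-Kedar and Turaev [12, Theorem 3]. They place $N$ repelling particles on one KAM-nondegenerate elliptic orbit of the billiard and prove non-ergodicity at all high energies. They need three conditions on a minimum of the interaction averaged along that orbit:

- (IP1) it is non-degenerate and is accumulated by KAM tori of an auxiliary system with $N-1$ degrees of freedom;
- (IP2) it is free of collisions;
- (IP3) at this minimum, no two particles hit the wall simultaneously.

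These conditions must be checked for each container, potential and $N$. Condition IP2 fails for orbits that retrace themselves. Condition IP3 addresses a real loss of smoothness: at simultaneous impacts the averaged potential need not be $C^3$ [12, Lemma 5.1]. For rectangular boxes, [12] also treats simultaneous impacts, under further non-degeneracy conditions.

We remove all three conditions in the following settings.

- For $d\ge3$, and a residual subset of the smooth containers considered in [12], the interaction is arbitrary. It need not even be repelling (Theorems 1 and 2).
- For convex planar containers, the assumption of an elliptic orbit is removed as well. No genericity of any kind is needed (Theorem 3).
- For every smooth container considered in [12] and every sufficiently repelling interaction, non-ergodicity holds for an open and dense set of wall potentials. The particles may occupy a positive fraction of the volume (Theorem 4).

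**Many-body KAM theory.** Placing particles on different, non-intersecting paths is proposed, without proof, in [12, Section 6]. The obstacle is that particles with incommensurate periods come arbitrarily close to simultaneous impacts. We avoid it by adding particles one at a time. The earlier particles are kept at finite energy while the energy of the new one tends to infinity, so only one particle is ever in the singular billiard limit.

Hierarchies of scales are familiar from celestial mechanics [2]. Dolgopyat, Fayad and Paradela [5] use a hierarchy of masses to construct tori for infinitely many weakly coupled particles at bounded energy. Here the masses are equal and the coupling is not small. From [12, Lemma 3.3] we borrow the idea of applying KAM theory to a long iterate of the return map. The division of the boundary layer into two zones follows [11, 12, 16].

Section 2 states the results. Section 3 shows how to add one fast particle. Sections 4–6 contain the proofs of the theorems, and Section 7 discusses what remains open.

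## 2 Setup and main results

A *container* is a bounded domain $D\subset\mathbb R^d$, $d\ge2$, with $C^\infty$ boundary. Consider

$$H_N^V=\sum_{n=1}^N\Big(\frac{|p_n|^2}{2}+V(q_n)\Big)+\sum_{n<n'}W(q_n-q_{n'}),\qquad q_n\in D,\quad |q_n-q_{n'}|>\rho. \tag{1}$$

Here $\rho\ge0$ is the particle diameter. An *interaction* is any even $C^\infty$ function $W$ on $\{|x|>\rho\}$.

### 2.1 The wall potential

Near $\partial D$ we use coordinates $(s,y)$, where $y$ is the distance to $\partial D$ and $s$ is the nearest boundary point.

**BD: Wall assumption.** *The function $V$ is $C^\infty$ in $D$, and for some $\alpha,c>0$ and all small $y$,*

$$|(y\partial_y)^i\partial_s^jV|\le C_{ij}\,y^{-\alpha}\quad\text{for all } i,j,\qquad -\partial_yV\ge c\,y^{-\alpha-1}. \tag{2}$$

We call such $V$ a *wall potential of order $\alpha$*. The potentials $Q^{-\alpha}$ of [12], with $Q$ a defining function of $\partial D$, are examples. We say that $V$ is a wall potential *near* a compact set $\Gamma\subset\overline D$ if smoothness and (2) hold in the part of $D$ lying in some neighborhood of $\Gamma$.

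**Definition 2.1.** System (1) has *stable high energy motions* if for every $h$ there is $E_0$ with the following property. For each $E\ge E_0$, the level $\{H_N^V=E\}$ contains a compact invariant set filled by quasi-periodic motions, such that

- both the set and its complement have positive Liouville measure;
- on the set, $|p_n|^2/2+V(q_n)>h$ for every $n$.

Such a system is non-ergodic at all large energies. By compactness, the particles stay away from collisions for all time. Possible incompleteness of the flow elsewhere plays no role.

### 2.2 Invariant tori

Let $\mathbb T^m=\mathbb R^m/\mathbb Z^m$. An invariant torus of a smooth symplectic map $F$ is a *twist torus* if it is given by $I=0$ in smooth symplectic coordinates $(\theta,I)\in\mathbb T^m\times\mathbb R^m$ in which

$$F(\theta,I)=(\theta+\omega+AI,\ I)+O(|I|^2),\qquad \det A\neq0, \tag{3}$$

with $(\omega,1)$ Diophantine. An invariant torus of a Hamiltonian is a *Kolmogorov torus* if, in such coordinates,

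$$H=\mathrm{const}+\nu\cdot I+\tfrac12I\cdot\Omega I+O(|I|^3),\qquad\det\Omega\ne0, \tag{4}$$

with $\nu$ Diophantine. An elliptic fixed point or equilibrium is *KAM-nondegenerate* if it has no resonances up to order four and the twist matrix of its Birkhoff normal form is invertible.

We use the following classical facts; see [2, 4, 9, 10, 18].

**(K1)** A twist torus persists, with the same rotation vector, under $C^\infty$-small exact symplectic perturbations. The coordinates in (3) can be chosen to depend continuously on the map in the $C^\infty$ topology, and smoothly on parameters. Kolmogorov tori persist in the same way under perturbations of the Hamiltonian.

**(K2)** Every neighborhood of a twist torus contains a compact set of positive measure which is a union of invariant Diophantine tori.

**(K3)** The coordinates in (3) can be chosen so that $F(\theta,I)=(\theta+\nabla h_0(I),I)$, up to terms vanishing to infinite order at $I=0$.

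**(K4)** A KAM-nondegenerate elliptic fixed point $x_0$ has, for a sequence $r\to0$, twist tori parametrized by
$$\theta\mapsto x_0+r\Big(\sum_{j=1}^m\operatorname{Re}(\zeta_je^{2\pi i\theta_j})+o(1)\Big),$$
with $o(1)$ in $C^4$. Here $\zeta_j,\bar\zeta_j$ form an eigenbasis of $DF(x_0)$. A KAM-nondegenerate elliptic equilibrium is accumulated by Kolmogorov tori.

Let $B$ be the billiard map of $D$. All billiard orbits below are *regular*, meaning that they meet $\partial D$ only transversally. A *billiard torus* $\mathcal T$ is a twist torus of some iterate $B^k$ which consists of regular orbits. Its *trace* $\Gamma(\mathcal T)\subset\overline D$ is the compact set swept by these orbits. The time average along any of them defines a probability measure $\mu_{\mathcal T}$ on the trace.

By (K4), a KAM-nondegenerate elliptic orbit $L$ is surrounded by billiard tori. Their traces converge to the path of $L$, and their measures converge to the normalized length $\mu_L$ on this path.

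### 2.3 Arbitrary interactions

**Theorem 1.** *Suppose that $D$ has $N$ billiard tori whose traces are at mutual distances greater than $\rho$. Then system (1) has stable high energy motions for every wall potential $V$ and every interaction $W$.*

Give the space of containers the $C^\infty$ topology. Let $\mathcal E$ be the open set of containers with a KAM-nondegenerate elliptic orbit. This is the assumption on the billiard in [12, Theorem 3].

**Theorem 2.** *Let $d\ge3$. For every $N$ there is an open and dense subset $\mathcal E_N$ of $\mathcal E$ with the following property. If $D\in\mathcal E_N$ and $\rho$ is smaller than a positive number depending only on $D$ and $N$, then system (1) has stable high energy motions for every wall potential and every interaction.*

*In particular, for $D$ in the residual set $\bigcap_N\mathcal E_N$, point particles have stable high energy motions for all $N$, $V$ and $W$.*

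### 2.4 Convex planar containers

In the plane we use a different geometry, which requires some control of the singularity of $W$.

**IP: Regular singularity assumption.** *For $|x|$ close to $\rho$, one of the following holds.*

(a) *$\rho=0$, and $|\partial^jW(x)|\le C_j|x|^{-\beta-|j|}$ for all $j$, where $1<\beta<\alpha+1$.*

(b) *$W(x)=\phi(|x|)$, where $|\phi^{(j)}(r)|\le C_j(r-\rho)^{-\beta-j}$ for all $j$, and $-\phi'(r)\ge c(r-\rho)^{-\beta-1}$ with $c>0$. Here $\beta>1$ if $\rho=0$, and $\beta>1/2$ if $\rho>0$.*

For every $\alpha>0$, case (a) includes all smooth potentials and the potentials $\pm\log|x|$, $\pm|x|^{-1}$ and $\pm e^{-|x|}/|x|$. Case (b) includes the Lennard-Jones potential. Together they cover $|x|^{-\gamma}$ for every $\gamma>0$.

**Theorem 3.** *Let $D\subset\mathbb R^2$ be convex with positive boundary curvature, and let $R_{\min}$ be its least radius of curvature. Let $V$ be a wall potential, let $W$ satisfy IP, and let $(N-1)\rho<R_{\min}$. Then system (1) has stable high energy motions. For point particles this holds for every $N$.*

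### 2.5 Containers with one elliptic orbit

The last result needs no genericity of the container. Its growth condition is that of [12, Lemma 2.2].

**Theorem 4.** *Let $d\ge2$, let $D$ have a KAM-nondegenerate elliptic orbit $L$, and let $V$ be a wall potential. Let $W(x)\ge C_1/(|x|-\rho)-C_2$, with $C_1>0$. Suppose that $D$ contains $N-1$ points at distance greater than $\rho$ from each other and from the path of $L$.*

*Then, for an open and dense set of $v\in C^\infty(\overline D)$, every sufficiently high level of $H_N^{V+v}$ contains a positive measure set of quasi-periodic motions and is non-ergodic.*

The packing condition is automatic for $\rho=0$. For $\rho>0$ it allows $N$ of order $\rho^{-d}$, whereas a choreography on $L$ holds $O(\rho^{-1})$ particles. In Theorem 4, unlike Theorems 1–3, only one particle is fast.

## 3 Adding a fast particle

All four theorems rest on the following statement.

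**Proposition 3.1.** *Let $\mathcal T$ be a billiard torus with trace $\Gamma$, and let $V$ be a wall potential near $\Gamma$. Let $\Lambda\subset\mathbb R^{2l}$ be a torus, and let $G(q,z)$ be smooth in a neighborhood $\mathcal O$ of $\Gamma\times\Lambda$ in $\mathbb R^d\times\mathbb R^{2l}$. Assume that $\Lambda$ is a Kolmogorov torus of*
$$\overline G(z)=\int G(q,z)\,d\mu_{\mathcal T}(q).$$
*Then $H=|p|^2/2+V(q)+G(q,z)$ has the following invariant sets, on which $(q,z)\in\mathcal O$:*

(i) *on every sufficiently high level $H=E$, a compact set of quasi-periodic motions which has positive measure and a complement of positive measure;*

(ii) *for some arbitrarily large values of $E$, a Kolmogorov torus in the level $H=E$.*

*On these sets $|p|^2/2+V(q)=E+O(1)$. If no reflection of $\mathcal T$ is perpendicular to $\partial D$, then also $|p|^2\ge cE$. The case $l=0$, with no variables $z$, is allowed.*

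The proof runs as follows. Lemma 3.2 gives the expansion of a return map of the fast particle. Lemma 3.3 shows that a long iterate of this map is close to the product of an integrable twist map and a map of the flow of $\overline G$. This yields (i). Lemma 3.4 then yields (ii), which is what allows another particle to be added.

Throughout this section, estimates of maps hold with any fixed number of derivatives, uniformly on compact sets.

### 3.1 The boundary layer

Put $\varepsilon=(2E)^{-1/2}$, $P=\varepsilon p$ and $\tau=t/\varepsilon$. Let $X_G$ be the Hamiltonian field of $G$ in the variables $z$. The equations of motion become

$$q'=P,\qquad P'=-\delta\nabla V(q)-a\,\partial_qG(q,z),\qquad z'=b\,X_G(q,z), \tag{5}$$

where $\delta=a=\varepsilon^2$ and $b=\varepsilon$. For the moment, regard $\delta,a,b$ as independent small parameters. For $\delta=0$, supplement (5) by elastic reflection at $\partial D$.

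Choose $\eta>0$ so small that every visit of an orbit of $\mathcal T$ to the layer $y\le\eta$ contains exactly one reflection, with $|y'|$ bounded away from zero throughout the visit.

**Lemma 3.2.** *Consider initial data near those of the orbits of $\mathcal T$, with $z$ near $\Lambda$. As $\delta\to0$, the map from entry into the layer to exit from it, and the time spent in the layer, converge to those for $\delta=0$. The convergence is $C^\infty$ in the initial data and in $(a,b)$. Along the trajectories, all variables except the normal momentum converge uniformly.*

*Proof.* Let $u$ and $P_s$ be the momenta conjugate to $y$ and $s$, and set $\zeta=(s,P_s,z,a,b,\tau)$. The kinetic energy is $u^2/2$ plus a smooth function of $(s,y,P_s)$. With $e=u^2/2+\delta V$, the equations take the form

$$y'=u,\qquad u'=-\delta\,\partial_yV+\Phi_0(y,\zeta),\qquad (e,\zeta)'=\Phi_1(y,u,\zeta,\delta\,\partial_sV). \tag{6}$$

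The functions $\Phi_0,\Phi_1$ are smooth and independent of $\delta$. Note that $\delta\,\partial_yV$ cancels in $e'$.

Choose $e_0>0$ such that $e\ge2e_0$ on the limiting trajectories. By (2), there is a constant $R$ such that $|\delta V|\le e_0/2$ for $y\ge y_\delta:=R\delta^{1/\alpha}$.

*Outer zone.* For $y_\delta\le y\le\eta$, take $y$ as the independent variable and $(e,\zeta)$ as the unknowns, with $u=\mp\sqrt{2(e-\delta V)}$. In the region $e\ge e_0$, the right-hand side and all its derivatives in $(e,\zeta)$ are bounded. By (2), they differ from their values at $\delta=0$ by $O(\delta y^{-\alpha})$. Bounded convergence gives
$$\int_{y_\delta}^\eta\delta y^{-\alpha}\,dy\to0.$$
Apply Gronwall's inequality to the equation and to its variational equations. It shows that the incoming and outgoing maps between $y=\eta$ and $y=y_\delta$ converge in $C^\infty$ to the limiting maps between $y=\eta$ and $y=0$.

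*Inner zone.* Put $y=\delta^{1/\alpha}Y$ and $\widetilde V(s,Y)=\delta V(s,\delta^{1/\alpha}Y)$, and use $\delta^{-1/\alpha}\tau$ as time. Then
$$\dot Y=u,\qquad \dot u=-\partial_Y\widetilde V+O(\delta^{1/\alpha}),\qquad(\dot e,\dot\zeta)=O(\delta^{1/\alpha}).$$
By (2), $\widetilde V$ is bounded in $C^\infty$ on compact subsets of $\{Y>0\}$. For $Y\le R$ it satisfies
$$\widetilde V\ge (c/\alpha)Y^{-\alpha}-O(\delta),\qquad-\partial_Y\widetilde V\ge cR^{-\alpha-1}.$$

As long as $e$ stays bounded, $u$ is bounded, $Y$ is bounded away from zero, and $\dot u$ exceeds a positive constant. Hence the orbit returns to $Y=R$ after a bounded time, during which $e$ changes by $O(\delta^{1/\alpha})$. It returns transversally, with $u\ge\sqrt{e_0}$. The return time therefore has bounded derivatives, and the change of $(e,\zeta)$ is $O(\delta^{1/\alpha})$ in $C^\infty$.

Thus, in the limit, $(e,\zeta)$ is unchanged at the wall and $u$ changes sign. This is elastic reflection. ∎

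### 3.2 Long iterates

Angle brackets denote the mean over $\theta$. Let $\mathcal R(\theta,w)=(\theta+\omega,w)$, with $(\omega,1)$ Diophantine.

**Lemma 3.3.** *Let $F_\varepsilon=\mathcal R+\varepsilon Y_\varepsilon$, where $Y_\varepsilon(\theta,w)$ is bounded in $C^\infty$ and $\langle Y_\varepsilon\rangle\to Y(w)$. Let $\varphi_Y$ be the flow of $Y$. Then*
$$F_\varepsilon^K=\mathcal R^K\circ\varphi_Y^{K\varepsilon}+o(1),$$
*uniformly for bounded $K\varepsilon$, on compact sets where this flow exists for the times considered. The case with no angles is included.*

*Proof.* The equation $Z_\varepsilon\circ\mathcal R-Z_\varepsilon=Y_\varepsilon-\langle Y_\varepsilon\rangle$ has a solution bounded in $C^\infty$. Conjugation by $\mathrm{id}+\varepsilon Z_\varepsilon$ turns $F_\varepsilon$ into $\widetilde F=\mathcal R+\varepsilon\langle Y_\varepsilon\rangle+O(\varepsilon^2)$. Since $Y$ does not depend on $\theta$,
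$$\mathcal R^{-j-1}\widetilde F\,\mathcal R^j=\mathrm{id}+\varepsilon Y+o(\varepsilon)$$
uniformly in $j$. The composition of these maps over $0\le j<K$ is $\mathcal R^{-K}\widetilde F^K$. It is an Euler scheme for $Y$ with error $o(\varepsilon)$ per step. The discrete Gronwall inequality, applied to the scheme and its derivatives, proves the claim. ∎

### 3.3 From return maps to flows

**Lemma 3.4.** *For $E$ in an interval, let an iterate of a Poincaré map on the level $H=E$ have a twist torus. Suppose that this torus depends smoothly on $E$ and that its rotation vector $\varpi$ is constant. Let $\mathsf t(E)$ be the mean flight time of the iterate on the torus. If $\mathsf t'(E_*)\ne0$, then the orbits through the torus at $E=E_*$ fill a Kolmogorov torus of $H$.*

*Proof.* Solving the cohomological equation for the flight time gives a smooth family of Lagrangian immersions $\iota_E$ of a torus. They carry the linear flow with Diophantine frequency $\nu_E=(\varpi,1)/\mathsf t(E)$ to the flow of $H$.

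By minimality of the linear flow, the relation $\iota_E(\theta)=\iota_E(\theta')$ is preserved by all simultaneous translations of $\theta$ and $\theta'$. So $\iota_E$ is the quotient by a finite subgroup followed by an embedding. A finite covering does not affect non-degeneracy, and we work on the covering.

Choose coordinates of the form (4) near $\iota_{E_*}$, with $\nu=\nu_{E_*}$ and with $\Omega$ possibly singular. The twist of the Poincaré map means that the quadratic form $\Omega$ is non-degenerate on $\nu^\perp$; this is the usual iso-energetic condition.

Write $\iota_E=(\Theta_E,I_E)$ and differentiate the invariance equation in $E$ at $E_*$. The action component gives $(\nu\cdot\partial_\theta)\,\partial_EI_E=0$, so $\xi=\partial_EI_E$ is a constant vector. The mean of the angle component, and the identity $H\circ\iota_E=E$, give
$$\Omega\xi=-\frac{\mathsf t'}{\mathsf t}\,\nu,\qquad\nu\cdot\xi=1.$$
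Thus $\xi$ is transversal and $\Omega$-orthogonal to $\nu^\perp$, and $\xi\cdot\Omega\xi=-\mathsf t'/\mathsf t\ne0$. Hence $\det\Omega\ne0$. ∎

### 3.4 Proof of Proposition 3.1

*The return map.* Let $\mathcal T$ be invariant under $B^k$, and put $m=d-1$. Use the section $y=\eta$, $y'>0$, and follow each orbit through $k$ reflections. On the level $H=E$, the variables $x=(s,P_s)$ and $z$ are coordinates on this section. The normal momentum is determined by
$$|P|^2/2+\varepsilon^2(V+G)=1/2.$$

Let $f_\varepsilon(x)$ be the corresponding map when $G=0$. It is exact symplectic. Outside the layer, (5) is a regular perturbation of free motion. So Lemma 3.2 shows that $f_\varepsilon$ converges to a map $f_0$, which is conjugate to $B^k$ by free flight.

In (5), the motion of $(q,P)$ is independent of $z$ and $b$ when $a=0$, and $z$ is constant when $b=0$. The term $G$ changes the initial normal momentum by $O(\varepsilon^2)$. Lemma 3.2 allows us to expand in $(a,b)$ uniformly in $\delta$. The return map $F_\varepsilon$, together with the physical time $t$, therefore satisfies

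$$\bar x=f_\varepsilon(x)+O(\varepsilon^2),\qquad \bar z=z+\varepsilon X_g(x,z)+o(\varepsilon),\qquad \bar t=t+\varepsilon T(x)+o(\varepsilon). \tag{7}$$

Here $T(x)$ is the length of the billiard path, and $g(x,z)$ is the integral of $G(\cdot,z)$ along it. On the invariant torus of $f_0$, put $\ell=\langle T\rangle$. By the definition of $\mu_{\mathcal T}$, we have $\langle g\rangle=\ell\,\overline G$.

*Scaling.* By (K1), $f_\varepsilon$ has the form (3), with $\omega$ independent of $\varepsilon$. The coordinates converge as $\varepsilon\to0$, and the twist matrices converge to an invertible matrix $A$. Put $I=\varepsilon J$. For bounded $J$, (7) becomes

$$\bar\theta=\theta+\omega+\varepsilon AJ+o(\varepsilon),\qquad\bar J=J+\varepsilon Y^J_\varepsilon,\qquad\bar z=z+\varepsilon X_g|_{I=0}+o(\varepsilon), \tag{8}$$

with $Y^J_\varepsilon$ bounded in $C^\infty$.

Let $\lambda_z$ be the Liouville form of the variables $z$. On the section, the full Liouville form is $\varepsilon^{-1}P_s\,ds+\lambda_z$. It differs from $\lambda=J\,d\theta+\lambda_z$ by a closed form. A Poincaré map preserves the integrals of the Liouville form over loops, and (8) preserves their homotopy classes. Hence $F_\varepsilon$ is exact with respect to $\lambda$.

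Apply this to a circle $\gamma$ on which only $\theta_i$ varies:
$$0=\oint_{F_\varepsilon\gamma}\lambda-\oint_\gamma\lambda=\varepsilon\oint_\gamma (Y^J_\varepsilon)_i\,d\theta_i+O(\varepsilon^2).$$
It follows that $\langle Y^J_\varepsilon\rangle\to0$. So Lemma 3.3 applies, with the averaged field

$$\dot\theta=AJ,\qquad\dot J=0,\qquad\dot z=\ell X_{\overline G},\qquad\dot t=\ell. \tag{9}$$

*The invariant tori.* Let $\nu$ be the frequency of $\Lambda$. Fix $\sigma_0>0$ and $\omega_*\in\mathbb R^m$ such that $(\omega_*,\sigma_0\ell\nu,1)$ is Diophantine. Almost every choice works, because $\nu$ is Diophantine. Then $\{J=0\}\times\Lambda$ is a twist torus of
$$\Psi(\theta,J,z)=\big(\theta+\omega_*+\sigma_0AJ,\ J,\ \varphi_{\overline G}^{\sigma_0\ell}(z)\big).$$

Since $A$ is invertible, there is a bounded sequence $J_K$ with $K\omega+\sigma_0AJ_K=\omega_*$ modulo $\mathbb Z^m$. Move the origin of $J$ to $J_K$. By (9) and Lemma 3.3,
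$$F_\varepsilon^K=\Psi+O(|K\varepsilon-\sigma_0|)+o(1).$$

By (K1), there is a fixed interval $\Delta$ around $\sigma_0$ such that $F_\varepsilon^K$ has a twist torus whenever $K$ is large and $K\varepsilon\in\Delta$. Its rotation vector is $(\omega_*,\sigma_0\ell\nu)$. Lemma 3.3 also controls the intermediate iterates. Consequently, if $\Delta$ is short enough, $(q,z)$ stays in $\mathcal O$ along the corresponding orbits.

For every small $\varepsilon$, some integer $K$ satisfies $K\varepsilon\in\Delta$. The orbits through the set given by (K2) form a compact invariant set of positive Liouville measure. This set can be taken in an arbitrarily small neighborhood of a torus of positive codimension in the level, so its complement has positive measure. This proves (i).

Now fix a large $K$ and let $\sigma=K\varepsilon$ run over $\Delta$. By (K1), we obtain a smooth family of twist tori over an interval of energies. By the last equation of (9), their mean flight time is $\sigma\ell+o(1)$, uniformly on $\Delta$ as $K\to\infty$. It is therefore non-constant, and Lemma 3.4 proves (ii).

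Finally, $G$ is bounded on all these sets, so $|p|^2/2+V=E+O(1)$. If no reflection is perpendicular, Lemma 3.2 keeps $P_s$ away from zero near the wall, and $|P|$ is close to $1$ elsewhere. This gives $|p|^2\ge cE$. ∎

## 4 Particles on separated paths

We first prove Theorem 1 by induction. We then show that a small deformation of the boundary produces, from one elliptic orbit, any number of elliptic orbits with disjoint paths.

### 4.1 Proof of Theorem 1

Let $\mathcal T_n$ be the tori and $\Gamma_n$ their traces. We prove the following claim by induction on $N$.

*For every $V$ which is a wall potential near $\Gamma_1\cup\dots\cup\Gamma_N$, the Hamiltonian $H_N^V$ has Kolmogorov tori on which each $q_n$ is arbitrarily close to $\Gamma_n$ and each $|p_n|^2/2+V(q_n)$ is arbitrarily large.*

For $N=1$ this is Proposition 3.1 with $l=0$. For $N>1$, let $z$ denote the variables of the first $N-1$ particles, and put

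$$G(q,z)=H_{N-1}^V(z)+\sum_{n<N}W(q_n-q). \tag{10}$$

Its average over a billiard torus $\mathcal T$ is

$$\overline G=H_{N-1}^{V+w_{\mathcal T}},\qquad w_{\mathcal T}(x)=\int W(x-q)\,d\mu_{\mathcal T}(q). \tag{11}$$

Take $\mathcal T=\mathcal T_N$. By the separation assumption, $w_{\mathcal T}$ is smooth in a neighborhood of $\Gamma_1\cup\dots\cup\Gamma_{N-1}$ in $\mathbb R^d$. So $V+w_{\mathcal T}$ is a wall potential near this set. The induction hypothesis gives a Kolmogorov torus $\Lambda$ of $\overline G$. The energies $|p_n|^2/2+V(q_n)$ are as large as we wish on $\Lambda$, because $w_{\mathcal T}$ is bounded near these traces.

Part (ii) of Proposition 3.1 completes the induction. Part (i), applied at the last step, proves the theorem. ∎

### 4.2 New elliptic orbits

Creating periodic orbits from resonant tori of a normal form is a classical device [17]. For billiards, the difficulty is that a deformation of the boundary is not local in phase space; compare [3]. We therefore first find a resonant orbit with one well isolated reflection point.

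**Lemma 4.1.** *Let $D$ have a KAM-nondegenerate elliptic orbit $L$ which passes through one of its reflection points, $s_0$, only once per period. Then every $C^\infty$-neighborhood of $D$ contains containers with KAM-nondegenerate elliptic orbits of arbitrarily large period.*

*Proof.* Let $F=B^k$ be the return map near the reflection at $s_0$. Put $m=d-1$, and use a boundary chart centered at $s_0$.

*Step 1: a resonant orbit with an isolated reflection.* Take a twist torus from (K4), with $r$ small and fixed. The other $k-1$ reflections of its orbits stay away from $s_0$. Its projection $S(\theta)$ to the boundary is such that $S/r$ is $C^4$-close to
$$S^{\rm lin}(\theta)=\sum_j\operatorname{Re}(\xi_je^{2\pi i\theta_j}),$$
where $\xi_j$ is the position component of $\zeta_j$. Each $\xi_j$ is non-zero, since a symplectic eigenplane cannot lie in the vertical Lagrangian subspace.

Every Lagrangian subspace is transversal to one of the coordinate Lagrangian subspaces of a given symplectic basis [1, §41]. For a basis adapted to the eigenplanes, each coordinate subspace is tangent to the linear torus at some point. Hence $DS$ is invertible on a closed ball $\mathcal B\subset\mathbb T^m$.

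Use the coordinates (K3). For a large prime $n$, choose $\omega_n\in n^{-1}\mathbb Z^m$ with $\omega_n-\omega=O(1/n)$. Solve $\nabla h_0(I_n)=\omega_n$, so that $I_n=O(1/n)$. The rotation by $\omega_n$ has period exactly $n$. The functions $S_n(\theta)=s(\theta,I_n)$ converge to $S$ in $C^\infty$.

For $c\in\mathbb T^m\setminus\{0\}$, let $|c|$ be its distance from $0$, and put
$$f_c(\theta)=\frac{S_n(\theta+c)-S_n(\theta)}{r|c|}.$$
Uniformly in $c$, this function is $C^3$-close to
$$\sum_j\operatorname{Re}\Big(\xi_j\,\frac{e^{2\pi ic_j}-1}{|c|}\,e^{2\pi i\theta_j}\Big).$$

Choose $j$ with the largest $|c_j|$. Then some component $f$ of $f_c$ satisfies $|\partial_{\theta_j}f|+|\partial^2_{\theta_j}f|\ge c_0>0$ and has bounded $C^3$ norm. So each $\theta_j$-circle splits into a bounded number of arcs, on each of which one of these two derivatives is bounded away from zero. It follows that
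$$\operatorname{meas}\{|f_c|\le t\}\le C\sqrt t,$$
uniformly in $c$ and $n$.

Apply this with $t=n^{-3}$ and $c=j\omega_n$, $0<j<n$. The excluded sets have total measure $O(n^{-1/2})$, and $|j\omega_n|\ge1/n$. Hence there is $\theta_*\in\mathcal B$, depending on $n$, such that $s_*=S_n(\theta_*)$ satisfies

$$|S_n(\theta_*+j\omega_n)-s_*|\ge rn^{-4},\qquad0<j<n. \tag{12}$$

*Step 2: scaling.* Fix a large integer $M$. Put $\sigma=n^{-5}$ and $\kappa=n^{-M}$, and introduce $(\psi,J)$ by
$$\theta=\theta_*+\sigma\psi,\qquad I=I_n+\frac{\sigma\kappa}{n}J.$$

For $|I|=O(1/n)$, the remainder in (K3) is smaller than every power of $1/n$, with all derivatives. The first $n$ iterates of the normal form and their inverses have polynomially bounded derivatives. So the first $n$ iterates of $F$ also differ from those of the normal form by less than every power of $1/n$. With $A=D^2h_0(0)$ we obtain, in $C^\infty$ on a fixed ball,

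$$F^n(\psi,J)=(\psi+\kappa AJ,\ J)+o(\kappa). \tag{13}$$

*Step 3: the deformation.* Let $U$ be a smooth compactly supported function on $\mathbb R^m$, to be chosen below. Let $c_*$ be the cosine of the angle with the normal at the reflection $(\theta_*,I_n)$. Move the boundary outwards by
$$b(s)=-\frac{a}{2c_*}\,U\Big(DS_n(\theta_*)^{-1}\frac{s-s_*}{\sigma}\Big),\qquad a=\frac{\sigma^2\kappa^2}{n}.$$
The $C^R$ norm of $b$ is $O(a\sigma^{-R})$, which tends to zero if $2M>5R$. So the deformed container can be put in any prescribed neighborhood of $D$.

The support of $b$ has diameter $O(\sigma)$. Orbits starting in our ball stay within $O(\sigma)$ of the resonant orbit for $n$ iterates. By (12), their intermediate reflections miss the support.

Label oriented lines by their intersection $s$ with the old boundary and their tangential momentum $P_s$ there. In these labels the old reflection is the identity. The deformation moves the reflection point by $O(a)$ and tilts the outer normal by $-\nabla b$ to first order. The new reflection is therefore
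$$(s,P_s)\mapsto\Big(s,\ P_s+2\sqrt{1-|P_s|^2}\;db(s)\Big)+O(a+a^2/\sigma^2).$$
The estimate holds with all derivatives in $(s-s_*)/\sigma$ and $P_s$, and the error is $o(a/\sigma)$.

The vector $(0,db)$ is the Hamiltonian field of $-b$. Moreover, $(s-s_*)/\sigma=DS_n(\theta_*)\psi+o(1)$ on our ball. Hence the new reflection changes $\theta$ by $O(a/\sigma)$, and it changes $I$ by $-(a/\sigma)(\nabla U(\psi)+o(1))$. Together with (13), this shows that the new map over $nk$ reflections is

$$\Pi(\psi,J)=(\psi,J)+\kappa\big(AJ,-\nabla U(\psi)\big)+o(\kappa). \tag{14}$$

*Step 4: ellipticity and twist.* After a linear symplectic change of $(\psi,J)$, the symmetric matrix $A$ is $\operatorname{diag}(e_j)$ with $e_j=\pm1$. Near the origin take
$$U=\sum_je_j\big(\tfrac12\nu_j^2\psi_j^2+\psi_j^4\big),$$
where the numbers $\nu_j>0$ and $2\pi$ are rationally independent. The field in (14) then describes uncoupled quartic oscillators. Its time-one map has a KAM-nondegenerate elliptic fixed point at the origin.

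By the implicit function theorem, $\Pi$ has a fixed point tending to the origin as $n\to\infty$. By Lemma 3.3, $\Pi^{1/\kappa}$ converges to the time-one map, so this fixed point is KAM-nondegenerate for $\Pi^{1/\kappa}$. It is then KAM-nondegenerate for $\Pi$ too. Indeed, a resonance of $\Pi$ would be inherited by its power, and taking a power multiplies the twist matrix by the exponent.

The resulting orbit is regular. It meets the support of $b$ once in $nk$ reflections, so its least period is $nk$. ∎

### 4.3 Proof of Theorem 2

Let $\mathcal E_N$ consist of the containers that have $N$ KAM-nondegenerate elliptic orbits with pairwise disjoint paths. This set is open. By (K4), Theorem 1 applies to its members whenever $\rho$ is smaller than the least distance between the paths. It remains to prove that $\mathcal E_N$ is dense in $\mathcal E$.

We use a theorem of Stojanov [15]; see also [8]. For a residual set of smooth boundaries:

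- every periodic orbit passes once per period through each of its reflection points, except that an orbit which retraces itself passes once through its two end points and twice through the others;
- geometrically distinct periodic orbits have no common reflection point.

Let $D\in\mathcal E$. By the first property, Lemma 4.1 applies after a small perturbation. Apply it $N$ times, with perturbations so small that $L$ and the orbits already constructed persist. This gives $N$ KAM-nondegenerate elliptic orbits with different periods. By the second property, after one more perturbation their paths $L_1,\dots,L_N$ have no common reflection points.

The translated paths $L_i+v_i$ and $L_j+v_j$ meet only if $v_i-v_j\in L_j-L_i$. The set $L_j-L_i$ is a finite union of parallelograms, so it has measure zero when $d\ge3$. Hence there are arbitrarily small vectors $v_i$ for which the translated paths are pairwise disjoint.

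Take a diffeomorphism of $\mathbb R^d$ which is $C^\infty$-close to the identity and equals the translation by $v_i$ near the reflection points of $L_i$. In the image of $D$, each $L_i+v_i$ is a regular periodic orbit with the same local return map as $L_i$. This image belongs to $\mathcal E_N$. ∎

## 5 Gas in a convex planar container

Here the fastest particle runs in a thin whispering gallery along the boundary. We show that its averaged field, added to $V$, is again a wall potential. The next particle can then run along this new wall, and so on.

Let $\gamma$ be the arc-length parametrization of $\partial D$. For $\rho<R_{\min}$ put $D_\rho=\{q\in D:\operatorname{dist}(q,\partial D)>\rho\}$. This is a smooth convex domain whose least radius of curvature is $R_{\min}-\rho$. On $D_\rho$ define
$$w(q)=\frac1{|\partial D|}\oint W(q-\gamma(t))\,dt.$$

**Lemma 5.1.** *Under Assumption IP, $V+w$ is a wall potential for $D_\rho$. Assumption IP remains valid with its order in place of $\alpha$.*

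*Proof.* Let $\mathbf n(s)$ be the inner normal. Put
$$x=\gamma(s)+y\,\mathbf n(s)-\gamma(s+t),\qquad|t|\le|\partial D|/2,$$
so that $w(s,y)$ is the mean of $W(x)$ over $t$.

*Point particles.* For small $y$, the length $|x|$ is comparable to $y+|t|$, and $(y\partial_y)^i\partial_s^jx=O(y+|t|)$. By the chain rule, and since $\beta>1$,
$$|(y\partial_y)^i\partial_s^jw|\le C\int(y+|t|)^{-\beta}dt\le C'y^{1-\beta}.$$

In case (a) the right-hand side is $o(y^{-\alpha})$. So $V+w$ satisfies (2) with the same $\alpha$.

In case (b), $\partial_yW(x)=\phi'(|x|)\,(x\cdot\mathbf n)/|x|$ for small $|x|$, and $x\cdot\mathbf n=y+O(t^2)$. Therefore
$$-\partial_yw\ge c\int_{|t|\le y}y^{-\beta-1}dt-C\int(y+|t|)^{-\beta}dt\ge c'y^{-\beta}$$
for small $y$. Thus $V+w$ has order $\max(\alpha,\beta-1)$.

*Particles of positive diameter.* Put $\tilde y=y-\rho$. Since $\rho<R_{\min}$, for small $\tilde y$ the point $\gamma(s)$ is the unique nearest boundary point, and this minimum of the distance is non-degenerate. Hence
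$$|x|-\rho=\tilde y+t^2g(s,y,t),$$
with $g$ smooth and positive. It follows that
$$|(\tilde y\partial_y)^i\partial_s^jw|\le C\int(\tilde y+t^2)^{-\beta}dt\le C'\tilde y^{1/2-\beta}.$$
For small $t$ we have $\partial_y|x|\ge1/2$, and the remaining values of $t$ contribute a smooth function. So $-\partial_yw\ge c\,\tilde y^{-\beta-1/2}$. Since $V$ is smooth on $\overline{D_\rho}$, the sum has order $\beta-1/2$.

Finally, case (b) of IP does not involve $\alpha$. ∎

*Proof of Theorem 3.* By Lazutkin's theorem [7, 9], the billiard map has smooth invariant graphs on which it is smoothly conjugate to a Diophantine rotation. On a sequence of these graphs, the angle with the boundary tends uniformly to zero. The billiard map is a monotone twist map, so these graphs are twist tori.

Their traces converge to $\partial D$. Their chords become uniformly short, and the ratio of each chord to the arc it subtends tends to one. Hence $\mu_{\mathcal T}$ converges weakly to the normalized arc length. For the field (11) this gives

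$$w_{\mathcal T}\to w\quad\text{in } C^\infty\text{ on compact subsets of }D_\rho. \tag{15}$$

We prove by induction on $N$ that, for all data satisfying the hypotheses, $H_N^V$ has Kolmogorov tori on which all the speeds $|p_n|$ are arbitrarily large. For $N=1$, apply Proposition 3.1 to a Lazutkin torus.

Let $N>1$. By Lemma 5.1, and since $(N-2)\rho<R_{\min}-\rho$, the induction hypothesis applies to $H_{N-1}^{V+w}$ in $D_\rho$. Fix one of the resulting tori. The positions of its particles lie in a compact set $\mathcal C\subset D_\rho$.

Now choose a Lazutkin torus $\mathcal T$ very close to the boundary. Its trace is at distance greater than $\rho$ from $\mathcal C$. By (15) and (K1), $H_{N-1}^{V+w_{\mathcal T}}$ has a Kolmogorov torus $\Lambda$ close to the fixed one.

Proposition 3.1 therefore applies to (10), and no reflection of $\mathcal T$ is perpendicular. Part (ii) completes the induction. Since $V$ is bounded below, part (i) proves the theorem. ∎

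## 6 One fast particle in a dense gas

For Theorem 4, we put $N-1$ particles near an equilibrium in the averaged field of the last one. We then check that a small change of the external potential alone makes this equilibrium KAM-nondegenerate.

*Proof of Theorem 4.* The case $N=1$ is contained in Proposition 3.1, so let $N>1$. At points farther than $\rho$ from the path of $L$, put $w_L(x)=\int W(x-q)\,d\mu_L(q)$. Let $\mathcal V$ be the set of $v$ for which $H_{N-1}^{V+v+w_L}$ has a Kolmogorov torus. It is open by (K1).

For $v\in\mathcal V$, this torus persists when $w_L$ is replaced by $w_{\mathcal T}$, where $\mathcal T$ is a billiard torus sufficiently close to $L$. Proposition 3.1(i) then gives the conclusion. It remains to show that $\mathcal V$ is dense. Since $V+v$ is again a wall potential, it suffices to approximate $v=0$.

Let $x$ be at distance $\rho+g$ from the path. Integrating the lower bound for $W$ along a segment issuing from the nearest point gives
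$$w_L(x)\ge c\log(1/g)-C.$$
So the potential energy of $H_{N-1}^{V+w_L}$ tends to $+\infty$ at the boundary of its configuration space. This space is non-empty by assumption. Hence the potential energy has a minimum, at which the particles occupy distinct points.

Let $x_1,\dots,x_l$, $l=(N-1)d$, be the Cartesian displacements from the minimum, and let $S\ge0$ be the Hessian there. Fix $t_i>0$ with rationally independent square roots. Because the points are distinct, we can choose $v$ so that, near the minimum,
$$\sum_nv(q_n)=\frac\sigma2\sum_it_ix_i^2+\kappa\sum_ix_i^4,$$
and $v\to0$ in $C^\infty$ as $\sigma,\kappa\to0$.

The matrix $S+\sigma\operatorname{diag}(t_i)$ is positive definite for $\sigma>0$. By Rellich's theorem, its eigenvalues $\nu_j^2$ and an orthogonal matrix $(O_{ij})$ of its eigenvectors can be chosen analytic in $\sigma>0$. Put
$$T_{jj'}=(2-\delta_{jj'})\sum_iO_{ij}^2O_{ij'}^2,$$
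where $\delta_{jj'}$ is the Kronecker symbol.

As $\sigma\to\infty$ we have, after relabeling, $\nu_j/\sqrt\sigma\to\sqrt{t_j}$ and $T\to\mathrm{Id}$. So neither $\det T$ nor any non-trivial integer combination of the $\nu_j$ vanishes identically. By analyticity, there are arbitrarily small $\sigma>0$ with $\det T\ne0$ and no resonances up to order four. Fix one of them.

The quartic term changes the fourth order Birkhoff normal form by its average over the linear oscillations, which is
$$\frac{3\kappa}2\sum_{j,j'}\frac{T_{jj'}}{\nu_j\nu_{j'}}I_jI_{j'}.$$
The twist determinant is thus a polynomial in $\kappa$ with non-zero leading coefficient. It is non-zero for arbitrarily small $\kappa$, and then $v\in\mathcal V$ by (K4). ∎

## 7 Discussion

The motions constructed here violate equipartition in a strong form. For fixed $h$, one particle keeps all but a bounded part of the energy forever, although the Hamiltonian is symmetric in the particles. Several questions are left open.

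**Comparable energies.** Our motions are not choreographies. Where IP1–IP3 hold, [12] gives stable motions in which the particles have nearly equal energies, and our method does not recover these. We do not know whether such motions exist for an arbitrary interaction.

**Quantitative estimates.** The induction gives no explicit bound for the energy threshold or for the measure of the invariant sets. It therefore says nothing about the limit $N\to\infty$ at fixed energy per particle.

**Other containers.** For a non-convex planar container with an elliptic orbit, and for containers outside the residual set of Theorem 2, our general result is Theorem 4, which requires a generic wall potential. Dispersing containers have no billiard tori and are not covered. Treating them would require a version of Proposition 3.1 for islands that shrink as the energy grows, such as those of [16].
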